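# A short elementary proof that planar sets determine many dot products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hanson, Roche-Newton and Senger proved that $N$ points in the plane determine at least $N^{2/3+1/3057}$ distinct dot products, up to logarithmic factors. We give a short self-contained proof, with the larger exponent $7/10$. It uses only the pigeonhole principle and the fact that a Möbius map is determined by three of its values. Changing the last step raises the exponent to $5/7$.

## 1. Introduction

For a finite set $P\subset\mathbb R^2$, let $\Lambda(P)=\{p\cdot q:p,q\in P\}$. We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if $X\le CY$ for an absolute constant $C$.

### Previous results

The Szemerédi–Trotter theorem gives $|\Lambda(P)|\gg|P|^{2/3}$. The main theorem of Hanson, Roche-Newton and Senger [3] was the first to improve the exponent:
$$|\Lambda(P)|\gg \frac{|P|^{2/3+1/3057}}{(\log |P|)^{O(1)}}. \tag{1}$$
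Kokkinos [5] improved the exponent to $2/3+7/1425$, using work of Roche-Newton and Wong [7]. To our knowledge the best previous bound is due to Lu [6], with exponent $2/3+7/885\approx 0.6746$ and no logarithmic loss.

All three proofs have the same three ingredients:

- the Szemerédi–Trotter theorem, which bounds the number of lines through the origin that meet $P$;
- a superquadratic lower bound for a seven-factor product and quotient set built from $1+sS$ and $1+s'S$, where $S$ is a set of slopes and $s,s'\in S$;
- Plünnecke–Ruzsa inequalities, which transfer this growth to $\Lambda(P)$.

Lu streamlines the third ingredient but needs all three. The second is proved by an iterated convexity argument, supplemented in [6, 7] by an Elekes–Szabó theorem.

### What is new

We prove (1) with none of these ingredients, and without quoting any result from the literature.

**Theorem 1.** Every finite $P\subset\mathbb R^2$ with $|P|\ge2$ satisfies
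$$|\Lambda(P)|\gg\left(\frac{|P|}{\log|P|}\right)^{7/10}.$$

Since $7/10>2/3+7/885$, this implies (1) and the bounds of Kokkinos and Lu, all without logarithmic loss. Section 2 contains the entire proof.

The optional Section 3 changes the last step of the proof and obtains more.

**Theorem 2.** Theorem 1 holds with $5/7$ in place of $7/10$.

The idea is as follows. For two points $p,p'$, the ratio $(p'\cdot q)/(p\cdot q)$ is a Möbius function of the slope of $q$. If $p$ and $p'$ are close in a suitable sense, this function sends most slopes into one small set. Few Möbius maps can do that, so there are few close pairs. On the other hand, if there are few dot products, then consecutive points on lines supply many close pairs.

### Sources of the ideas

Iosevich, Roche-Newton and Rudnev [4] used ratios of values of a skew-symmetric form to pass to projective invariants of directions. Step 2 below counts representations as in the proof of Ruzsa's triangle inequality. Step 3 is a pigeonhole argument on consecutive elements in the style of Solymosi [8]; see Solymosi and Tardos [9] for bounds on rich Möbius maps.

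The restriction to close pairs is in the spirit of the nearest pairs of [3] and the proximity method of Solymosi and Zahl [10]. Our distance is a version of the crossing distance of Chazelle and Welzl [1]. Joining consecutive points on lines is familiar from Székely [11]. The random sampling in Section 3 adapts a standard packing argument that goes back to Dudley [2].

## 2. Proof of Theorem 1

### 2.1. Setup

A *ray* means an open half-line starting at the origin. We first pass to a subset of $P$ with equally many points on each occupied ray.

Rotations about the origin preserve dot products. After a rotation by a multiple of $90^\circ$, at least $(|P|-1)/4$ points of $P$ lie in the quadrant $\{x>0,\ y\ge0\}$. Let $m_1\ge m_2\ge\cdots$ be the numbers of points on the occupied rays in this quadrant. Choose $n$ to maximize $nm_n$, and put $m=m_n$ and $N=mn$. Then $m_i\le N/i$ for every $i$, and summing over $i$ gives $N\gg|P|/\log|P|$. Keep $m$ points on each of the $n$ richest rays, and discard all other points.

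From now on, therefore:

> $P$ consists of $N=mn$ points, with exactly $m$ on each of the $n$ rays through $(1,s_1),\dots,(1,s_n)$, where $0\le s_1<\dots<s_n$.

Write $\Lambda=\Lambda(P)=\{\lambda_1<\dots<\lambda_D\}$. We must show that $D\gg N^{7/10}$, so we may assume that $D\le N/3$.

All the dot products are positive. Hence distinct points on one ray have distinct dot products with any fixed $q\in P$, and so $m\le D$. This gives the first inequality in
$$n\ge N/D\ge3,\qquad N\le D^2. \tag{2}$$
The last inequality holds because a point is determined by its dot products with two fixed points on different rays.

We measure distance in $\Lambda$ by position, setting $\delta(\lambda_i,\lambda_j)=|i-j|$. For $p,p'\in P$, define
$$d(p,p')=\frac1N\sum_{q\in P}\delta(p\cdot q,\;p'\cdot q).$$

### 2.2. There are few close pairs

**Lemma.** Let $k\ge1$ be real. Call $(p,p')\in P^2$ *close* if $p$ and $p'$ lie on different rays and $d(p,p')\le k$. Then the number of close pairs is $O(k^3D^3/N^2)$.

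*Proof.* **Step 1: each close pair gives a Möbius map.** To a close pair $p=(x,y)$, $p'=(x',y')$, assign the function
$$f(s)=\frac{p'\cdot(1,s)}{p\cdot(1,s)}=\frac{x'+y's}{x+ys}.$$
The denominator is positive for $s\ge0$, and $xy'-x'y\ne0$. Thus $f$ is a Möbius map and is strictly monotone on $[0,\infty)$.

Let $\mathcal F$ be the set of maps obtained in this way. A Möbius map determines its four coefficients up to a common factor, and $P$ contains only $m$ multiples of $p$. So there are at most $m|\mathcal F|$ close pairs.

**Step 2: these maps send most slopes into one small set.** Call $(a,b)\in\Lambda^2$ *short* if $\delta(a,b)\le20k$. There are at most $41kD$ short pairs. Let $T$ be the set of numbers that equal $b/a$ for at least $m/2$ short pairs $(a,b)$. Then
$$|T|\le 82\,kD/m. \tag{3}$$

Let $f\in\mathcal F$ come from the close pair $(p,p')$. The $m$ points $q\in P$ of slope $s_j$ give $m$ distinct pairs $(a,b)=(p\cdot q,\,p'\cdot q)$, each with $b/a=f(s_j)$. If $f(s_j)\notin T$, then more than $m/2$ of these pairs are not short. In that case the ray of slope $s_j$ contributes more than $10km$ to the sum
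$$\sum_{q\in P}\delta(p\cdot q,\,p'\cdot q)=N\,d(p,p')\le kmn .$$
Therefore
$$f(s_j)\in T\quad\text{for all but at most } n/10 \text{ indices } j. \tag{4}$$

**Step 3: few Möbius maps can do this.** Put $g=\lfloor n/3\rfloor$. Since $n\ge3$, we have $g\ge n/5$. Form the $g$ blocks $\{s_1,s_2,s_3\},\{s_4,s_5,s_6\},\dots$, and put $L=4|T|/g$. Call a block $B$ *good for* $f\in\mathcal F$ if

(a) $f(B)\subset T$, and

(b) the interval $[\min f(B),\max f(B)]$ contains at most $L$ elements of $T$.

Fix $f$. By (4), condition (a) fails for at most $n/10\le g/2$ blocks. Since $f$ is strictly monotone, the $g$ intervals in (b) are disjoint, so (b) fails for at most $g/4$ blocks. Thus at least a quarter of the blocks are good for $f$.

By averaging, some block $B$ is good for at least a quarter of the maps in $\mathcal F$. For such a map, there are at most $|T|$ choices for its value at the first element of $B$. There are then at most $2L$ choices for each of its other two values on $B$, by (a) and (b). Three values determine a Möbius map, so
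$$|\mathcal F|\le4|T|(2L)^2\ll |T|^3/n^2 .$$
By Step 1 and (3), the number of close pairs is at most
$$m|\mathcal F|\ll\frac{m}{n^2}\left(\frac{kD}{m}\right)^3=\frac{k^3D^3}{N^2}.\qquad\square$$

### 2.3. There are many close pairs

Take $k=3D^2/N$, which is at least $1$ by (2).

Fix $j$ and a point $q_j\in P$ of slope $s_j$. The $D$ parallel lines $\{z:z\cdot q_j=\lambda\}$, for $\lambda\in\Lambda$, cover $P$. On each of these lines, join consecutive points of $P$. This gives at least $N-D\ge2N/3$ segments. The endpoints of a segment have the same dot product with $q_j$, so they lie on different rays.

Define the *length* of a segment $pp'$ to be $d(p,p')$. For each $q\in P$, the function $z\mapsto z\cdot q$ is monotone along any line. Hence the sum of $\delta(p\cdot q,p'\cdot q)$ over the segments of one line telescopes and is at most $D$. Averaging over $q$ and summing over the $D$ lines shows that the segments have total length at most $D^2$. So at most $D^2/k=N/3$ of them are longer than $k$, and at least $N/3$ of them give close pairs.

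Different values of $j$ give segments in different directions, so there are at least $nN/3$ close pairs in all. By (2) and the Lemma,
$$\frac{N^2}{D}\le nN\ll\frac{k^3D^3}{N^2}\ll\frac{D^9}{N^5}.$$
Thus $D^{10}\gg N^7$. This proves Theorem 1, and with it (1). $\blacksquare$

## 3. Proof of Theorem 2

We keep the setup and the Lemma, and replace Section 2.3 by a better way of finding close pairs. We must show that $D\gg N^{5/7}$.

Let $E(k)$ be the number of all pairs $(p,p')\in P^2$ with $d(p,p')\le k$, including pairs on a common ray. If $p$ and $p'$ are the $i$th and $i'$th points of $P$ along one ray, then $\delta(p\cdot q,p'\cdot q)\ge|i-i'|$ for every $q\in P$. So pairs on a common ray contribute at most $(2k+1)N$ to $E(k)$. With the Lemma, this gives
$$E(k)\ll \frac{k^3D^3}{N^2}+kN\qquad(k\ge1). \tag{5}$$

Fix $\eta>0$ smaller than every gap between consecutive elements of $\Lambda$. Choose $(q,\lambda)\in P\times\Lambda$ uniformly at random, and draw the line $\{z:z\cdot q=\lambda+\eta\}$. This line avoids $P$. For a given $q$, exactly $\delta(p\cdot q,p'\cdot q)$ choices of $\lambda$ make it separate $p$ from $p'$. So it separates them with probability $d(p,p')/D$.

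Let $r$ be an integer with $1\le r\le D$, and draw $r$ such lines independently. They cut the plane into at most $1+r(r+1)/2\le2r^2$ regions. By Cauchy–Schwarz, at least $N^2/(2r^2)$ pairs in $P^2$ have both points in the same region. Taking expectations gives
$$\frac{N^2}{2r^2}\le\sum_{p,p'\in P}\left(1-\frac{d(p,p')}{D}\right)^r\le\sum_{p,p'\in P}e^{-r\,d(p,p')/D}.$$
Group the pairs according to the integer $i\ge1$ for which $i-1\le r\,d(p,p')/D<i$. By (5) and the convergence of $\sum_i i^3e^{-i}$, the last sum is at most
$$\sum_{i\ge1}e^{1-i}E(iD/r)\ll\frac{D^6}{r^3N^2}+\frac{DN}{r}.$$
Hence there is an absolute constant $C\ge1$ such that
$$1\le C\left(\frac{D^6}{rN^4}+\frac{rD}{N}\right)\qquad\text{for all integers }1\le r\le D. \tag{6}$$

Take $r=\lfloor N/(2CD)\rfloor$, which is at most $D$ by (2). If $r=0$, then $D\gg N$ and we are done. Otherwise $r\ge N/(4CD)$ and $CrD/N\le1/2$. Then (6) gives
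$$D^6\gg rN^4\gg N^5/D,$$
so $D\gg N^{5/7}$. $\blacksquare$

**Remark.** At $k=D$, every pair of points on different rays is close, and the Lemma reads $N^2\ll D^6/N^2$. This is the classical exponent $2/3$. The gain comes from taking $k$ smaller. The bound in the Lemma scales as $k^3$, because Möbius maps have three parameters, whereas $r$ lines cut the plane into only $O(r^2)$ regions.
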